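\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tm}{T_{\max}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Finite-time blow-up without symmetry]{Logarithmic energy estimates and finite-time blow-up without symmetry for a four-dimensional chemotaxis system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
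Mao, Liu and Li (2026) proved finite-time blow-up of radial low-energy solutions of
\[
u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad v_t=\Delta v-v+w,\qquad w_t=\Delta w-w+u
\]
in a four-dimensional ball under Neumann boundary conditions. We remove the symmetry. In every smooth bounded domain $\Omega\subset\mathbb R^4$ and at every cell mass $m$, each solution with energy below a constant depending only on $m$ and $\Omega$ blows up in finite time. Finite-time blow-up occurs at mass $m$ if and only if $m>32\pi^2$. For $m\notin32\pi^2\mathbb N$, all global solutions are bounded, and the optimal energy threshold is the infimum of the stationary energies.
\end{abstract}

\maketitle

\section{Introduction}

We study finite-time blow-up in the chemotaxis system with indirect signal production
\begin{equation}\label{sys}
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla v)&\text{for }x\in\Omega,\ t>0,\\
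v_t=\Delta v-v+w&\text{for }x\in\Omega,\ t>0,\\
w_t=\Delta w-w+u&\text{for }x\in\Omega,\ t>0,\\
\partial_\nu u=\partial_\nu v=\partial_\nu w=0&\text{for }x\in\partial\Omega,\ t>0,
\end{cases}
\end{equation}
where $\Omega\subset\mathbb R^4$ is any bounded domain with smooth boundary. For $m>0$, let $\mathcal I(m,\Omega)$ be the set of nonnegative initial data $u_0\in C(\bar\Omega)$, $v_0,w_0\in C^2(\bar\Omega)$ with $\int_\Omega u_0=m$ and $\partial_\nu v_0=\partial_\nu w_0=0$. Such data generate a unique classical solution on a maximal interval $[0,\Tm)$. It is smooth and positive for $t>0$, it conserves the cell mass, and $u$ is unbounded if $\Tm<\infty$ \cite{FS17}.

Dimension four plays the role for \eqref{sys} that dimension two plays for the fully parabolic Keller--Segel system. Planar solutions of the latter are bounded for $m<4\pi$, and radial solutions in a disk are bounded for $m<8\pi$ \cite{NSY}. Herrero--Vel\'azquez \cite{HV} constructed radial collapse. The nonradial unbounded solutions of Horstmann--Wang \cite{HW} come from an argument that leaves open whether they are global. Energy criteria for radial blow-up in finite time are due to Winkler \cite{W13} in dimensions at least three and to Mizoguchi--Winkler \cite{MW} in a disk. The threshold was identified with the infimum of the radial stationary energies in \cite{MW,Miz,LZ}.

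Let $A=1-\Delta$ with Neumann boundary conditions. Fujie--Senba \cite{FS17} found that solutions of \eqref{sys} satisfy $\F'=-\D$, where
\begin{align*}
\F&=\int_\Omega u\ln u-\int_\Omega uv+\frac12\|Av\|_2^2+\frac12\|w-Av\|_2^2,\\
\D&=\int_\Omega u|\nabla(\ln u-v)|^2+2\|A^{1/2}v_t\|_2^2.
\end{align*}
The energy is continuous at $t=0$ \cite[Section~4]{MLL}. Fujie--Senba proved boundedness of radial solutions for $m<64\pi^2$, and they obtained unbounded solutions under mixed boundary conditions in \cite{FS19}. Radial finite-time blow-up for a variant with an elliptic equation for $v$ was shown in \cite{MLL25}.

The closest result to ours is the main theorem of Mao--Liu--Li \cite{MLL}. For $\Omega=B_R$ and radial data with $\|w_0\|_{W^{1,5/4}}+\|v_0\|_{W^{2,7/4}}\le L$, it gives $\Tm\le2$ whenever $\F(0)\le-K(m,R,L)$. It also provides such data at every mass $m>64\pi^2$. Their proof bounds the energy by a logarithmic integral of the local mass excess, controls the residual $A^2v-u$ after integration in time, and combines the two in a spacetime inequality. We keep this scheme, but the estimates through the radial mass function have to be replaced.

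\subsection*{A logarithmic inequality without symmetry}
Completing the square as in \cite{MLL} gives
\begin{equation}\label{reduced}
\F\ge\E(u):=\int_\Omega u\ln u-\frac12\int_\Omega uA^{-2}u,
\end{equation}
with equality if $w=A^{-1}u$ and $v=A^{-2}u$.

\begin{proposition}\label{p:static}
There is $C=C(m,\Omega)$ such that every positive $u\in C^1(\bar\Omega)$ of mass $m$ satisfies
\[
-\E(u)\le C\ln\bigl(2+\|\nabla u-u\nabla A^{-2}u\|_1\bigr).
\]
\end{proposition}

Along a solution, our bound for the norm on the right involves the entropy as well as the dissipation; see \eqref{SD}. The main task is therefore to control the entropy of a solution for as long as it exists.

\subsection*{Main results}
Let $L\ge1$ satisfy $\|v_0\|_2+\|w_0\|_{4/3}\le L$, and put
\[
\beta(t)=1+\int_\Omega(u-\ln u)\ge1+\|\ln u(t)\|_1.
\]

\begin{proposition}\label{p:closed}
There is $C=C(m,\Omega)$ such that, for all data in $\mathcal I(m,\Omega)$,
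\begin{equation}\label{closed}
-\F(t)\le C\ln\left(2+\frac{L+\beta(t)+\int_0^{t+\delta}\D}{\delta}\right)
\end{equation}
whenever $0<\delta\le\min\{1,t\}$ and $t+\delta<\Tm$. If $m\notin32\pi^2\mathbb N$, the term $\beta(t)$ can be omitted.
\end{proposition}

\begin{theorem}\label{thm}
Let $\Omega\subset\mathbb R^4$ be a smooth bounded domain and let $m>0$. There are $K,c>0$, depending only on $m$ and $\Omega$, such that the following hold for data in $\mathcal I(m,\Omega)$.
\begin{enumerate}
\item[(i)] If $\F(0)<-K$, then $\Tm<\infty$.
\item[(ii)] Suppose that $m\notin32\pi^2\mathbb N$, or that $u_0>0$ on $\bar\Omega$ and $\|\ln u_0\|_1\le L$. Then
\[
\min\{1,\Tm\}\le2Le^{c\F(0)}.
\]
\item[(iii)] Data with $\Tm<\infty$ exist if and only if $m>32\pi^2$. In a ball, radial data with $\Tm<\infty$ exist if and only if $m>64\pi^2$. In both cases they can be chosen smooth and positive.
\item[(iv)] Let $m\notin32\pi^2\mathbb N$. Then every global solution is bounded. In \textup{(i)}, $-K$ can be replaced by the infimum $\F_*(m)$ of the energies of steady states of mass $m$, and by no larger number.
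\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) needs no symmetry, no bound on the initial signals and no restriction on the mass. The existence of radial blow-up in (iii) is the result of \cite{MLL}. We do not know whether the condition on $\ln u_0$ in the lifespan bound (ii) can be dropped when $m\in32\pi^2\mathbb N$. The radial bound $\Tm\le2$ of \cite{MLL} does not require it.
\end{remark}

Section~\ref{s:space} contains the spatial estimates. They use the symmetrization of Senba--Suzuki \cite{SS} and ideas from the elliptic concentration analysis of Brezis--Merle \cite{BM} and Li--Shafrir \cite{LS}; see \cite{RW} for a fourth-order problem. Section~\ref{s:time} proves an endpoint estimate for the residual and a weak-$L^1$ bound in time for the entropy. Section~\ref{s:closed} proves Proposition~\ref{p:closed} and Theorem~\ref{thm}.

\section{Spatial energy and local mass estimates}\label{s:space}

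Unless stated otherwise, $C$, $c$ and the constants implicit in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $m$ and $\Omega$. We write $B_r(y)=\{x\in\Omega:|x-y|<r\}$. We fix a small $r_0=r_0(\Omega)\in(0,1)$ and a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\subsection{The Green function}
Let $d\in C^\infty(\mathbb R^4)$ be positive in $\Omega$ and equal to the signed distance from $\partial\Omega$ near $\partial\Omega$. On $\bar\Omega\times\bar\Omega$ define
\[
\sigma(x,y)^2=|x-y|^2+4d(x)d(y),\qquad b(x,y)=d(y)-d(x)+\nabla d(x)\cdot(x-y).
\]
Then $\sigma\approx|x-y|+d(x)+d(y)$, and $\sigma$ is Lipschitz continuous. Let $\mathfrak a$ be the ideal of $C^\infty(\bar\Omega\times\bar\Omega)$ generated by $d(x)$, $d(y)$ and the components of $x-y$. Elements of $\mathfrak a^l$ are $O(\sigma^l)$, and $\sigma^2,b\in\mathfrak a^2$. Direct computation gives
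\begin{equation}\label{sigma}
\begin{gathered}
|\nabla_x\sigma^2|^2-4\sigma^2=16d(y)b+16d(y)^2(|\nabla d(x)|^2-1)\in\mathfrak a^3,\qquad\Delta_x\sigma^2-8\in\mathfrak a,\\
\nabla d(x)\cdot\nabla_x(|x-y|^2+\sigma^2)=4b\quad\text{for }x\in\partial\Omega.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:green}
Write the kernel of $A^{-2}$ as
\[
G(x,y)=-\frac1{8\pi^2}\bigl(\ln|x-y|+\ln\sigma(x,y)\bigr)+H(x,y).
\]
Then $H(\cdot,y)$ is bounded in $W^{1,8}(\Omega)\subset C^{1/2}(\bar\Omega)$, uniformly in $y\in\Omega$. Let $r\le r_0$, and let $\varphi\in C^\infty(\bar\Omega;\mathbb R^4)$ be tangent to $\partial\Omega$, vanish outside a ball of radius $2r$, and satisfy $|\nabla^k\varphi|\lesssim r^{1-k}$ for $0\le k\le4$. Then $\LL=\varphi(x)\cdot\nabla_x+\varphi(y)\cdot\nabla_y$ satisfies
\[
\bigl|\LL\ln|x-y|\bigr|+|\LL\ln\sigma|\lesssim1,\qquad|\LL H|\lesssim\sqrt r.
\]
\end{lemma}

\begin{proof}
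Since $\varphi$ is uniformly Lipschitz and tangent, $|\varphi\cdot\nabla d|\lesssim d$. Hence $\LL a=O(\sigma^l)$ for $a\in\mathfrak a^l$, and the bounds for the logarithms follow.

The fundamental solution of $(1-\Delta)^2$ in $\mathbb R^4$ is $\gamma(|x|^2)$, where $\gamma(s)=K_0(\sqrt s)/8\pi^2$ and $K_0$ is the modified Bessel function. That of $1-\Delta$ is $\gamma_1(|x|^2)$, where $\gamma_1=\gamma-4s\gamma''-8\gamma'$. On bounded intervals, $|\gamma^{(j)}(s)|\lesssim s^{-j}$ for $j\ge1$, and $s\mapsto\gamma(s^2)+(\ln s)/8\pi^2$ is Lipschitz continuous. It therefore suffices to prove the assertions with $H$ replaced by
\[
H_0=G-\gamma(|x-y|^2)-\gamma(\sigma^2).
\]
Let $G_1$ be the kernel of $A^{-1}$ and put $H_1=G_1-\gamma_1(|x-y|^2)-\gamma_1(\sigma^2)$. Both $H_0$ and $H_1$ are smooth on $\bar\Omega\times\Omega$.

Let $\mathcal S_k$ consist of the finite sums of terms $a\gamma^{(j)}(\sigma^2)$ with $j\ge1$, $a\in\mathfrak a^l$ and $l-2j\ge k$. An $x$-derivative maps $\mathcal S_k$ to $\mathcal S_{k-1}$, and $|f|+|\LL f|\lesssim\sigma^k$ for each fixed $f\in\mathcal S_k$. By \eqref{sigma},
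\[
(1-\Delta_x)H_1\in\mathcal S_{-3},\qquad(1-\Delta_x)H_0-H_1\in\mathcal S_{-1}.
\]
For $x\in\partial\Omega$, the derivatives $\nabla d\cdot\nabla_xH_1$ and $\nabla d\cdot\nabla_xH_0$ agree with $-4b\gamma_1'(\sigma^2)\in\mathcal S_{-2}$ and $-4b\gamma'(\sigma^2)\in\mathcal S_0$, respectively.

Put $p=8/7$ and $[f]_k=\sup_y\bigl(\|f(\cdot,y)\|_{W^{k,p}}+\|\LL f(\cdot,y)\|_{W^{k,p}}\bigr)$. For $0\le j\le3$ we have $\|\nabla^{j+1}\varphi\|_{4/j}\lesssim1$. By the H\"older and Sobolev inequalities, multiplication by $\nabla^{j+1}\varphi$ is thus uniformly bounded from $W^{j,p}$ to $L^p$. For any fixed differential operator $P$ in $x$ of order $i$ with smooth coefficients, Leibniz's rule then gives
\begin{equation}\label{comm}
\|(P\LL-\LL P)f\|_{W^{k,p}}\lesssim\|f\|_{W^{k+i,p}}\quad\text{for }k+i\le4.
\end{equation}
Since $3p<4$, it follows that $[f]_k\lesssim1$ for $f\in\mathcal S_{k-3}$ and $0\le k\le3$.

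If $\nabla d\cdot\nabla_xf-g$ vanishes for $x\in\partial\Omega$, then so does $\LL(\nabla d\cdot\nabla_xf-g)$, by tangency. The $L^p$ estimates for the Neumann problem, applied first to $f$ and then to $\LL f$, together with \eqref{comm} yield
\[
[f]_{k+2}\lesssim[(1-\Delta_x)f]_k+[g]_{k+1}\quad\text{for }k=0,2.
\]
Thus $[H_1]_2\lesssim1$ and then $[H_0]_4\lesssim1$. We have $W^{4,p}\subset W^{1,8}\subset C^{1/2}$, and $\LL H_0$ is symmetric, so $\LL H_0$ is uniformly $C^{1/2}$ in each variable. It vanishes when both variables lie outside the given ball. Hence $|\LL H_0|\lesssim\sqrt r$.
\end{proof}

\subsection{The local mass and the energy}
In the rest of this section, $u\in C^1(\bar\Omega)$ is positive with mass $m$, and $v\in C^1(\bar\Omega)\cap H^3(\Omega)$. Set
\begin{gather*}
z=A^{-2}u,\qquad h=v-z,\qquad\mu=\ln u-v,\qquad J=\nabla u-u\nabla z=u\nabla\mu+u\nabla h,\\
S=2+\int_\Omega u\ln_+u,\qquad\D_*=\int_\Omega u|\nabla\mu|^2+\|h\|_{H^3}^2,\qquad\Lambda=2+\sqrt{\D_*}.
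\end{gather*}
Note that $\|h\|_{C^{1/2}}+\|\nabla h\|_8\lesssim\Lambda$. For $y\in\bar\Omega$ define
\[
M(y,r)=\int_{B_r(y)}u,\quad N(y,r)=M(y,r)+\int_{\{\sigma(y,\cdot)<r\}}u,\quad V(y,r)=\frac1{8\pi^2}\int_r^1N(y,s)\frac{\dd s}s.
\]
Both $M$ and $N-M$ are nondecreasing in $r$, and $M\le N\le2M$. Fubini's theorem and Lemma~\ref{l:green} give
\begin{equation}\label{zV}
z(x)=V(x,0)+O(1),\qquad V(x,r)=V(y,r)+O(1)\quad\text{for }|x-y|\le r\le1.
\end{equation}

We use two consequences of Jensen's inequality. The first is
\begin{equation}\label{gibbs}
\int_\Omega uf\le\int_\Omega u\ln u+m\ln\Bigl(\frac1m\int_\Omega e^f\Bigr).
\end{equation}
The second is that, for $\alpha>0$, $N_0\ge1$ and $N(x,r)\le N_0$,
\begin{equation}\label{jensen}
\exp\Bigl(\frac\alpha{N_0}\int_0^rN(x,s)\frac{\dd s}s\Bigr)\le1+2r^\alpha\int_{B_r(x)}\frac{u(\xi)}{|x-\xi|^\alpha}\dd\xi.
\end{equation}
Here one averages $\alpha\ln(r/s)$ against the probability measure on $(0,r]$ whose distribution function is $N(x,s)/N_0$ for $s<r$.

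The next lemma replaces the radial quadratic mass identity of \cite{MLL}. With $\varpi(s)=\min\{s,1/s\}$, put
\[
\omega(y,r)=\sqrt r+\varpi\Bigl(\frac{d(y)}r\Bigr)+\int_\Omega u(x)\varpi\Bigl(\frac{|x-y|}r\Bigr)\dd x,\qquad\text{so that}\quad\int_0^1\omega(y,r)\frac{\dd r}r\lesssim1.
\]

\begin{lemma}\label{l:poho}
Let $y\in\bar\Omega$ and $r\le r_0$. Put $m_*=64\pi^2$ if $d(y)\ge r$, and $m_*=32\pi^2$ otherwise. Then, at $(y,r)$,
\[
M|M-m_*|+M|N-64\pi^2|\lesssim\omega+r\int_{B_{2r}(y)}|J|.
\]
\end{lemma}

\begin{proof}
Fix a large constant $\kappa$. If $1/\kappa\le d(y)/r\le\kappa$, then $\omega\gtrsim1$ and the claim is trivial. Otherwise put $\varphi(x)=\chi(|x-y|/r)\psi(x)$, where
\[
\psi(x)=\begin{cases}x-y&\text{if }d(y)>\kappa r,\\x-y-(b(x,y)-d(y))\nabla d(x)&\text{if }d(y)<r/\kappa.\end{cases}
\]
In the second case, $\psi\cdot\nabla d=d$ and $\nabla\psi=\mathrm{Id}+O(r)$ for $|x-y|\le2r$. So Lemma~\ref{l:green} applies in both cases. By the symmetry of $G$,
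\begin{equation}\label{symm}
-\int_\Omega J\cdot\varphi=\int_\Omega u\,\nabla\cdot\varphi+\frac12\iint\LL G(x,\xi)u(x)u(\xi)\dd x\dd\xi.
\end{equation}

Call $x$ inner if $|x-y|<r/\kappa$ and outer if $|x-y|>\kappa r$. The remaining points carry mass $O(\omega)$, and $\nabla\cdot\varphi$ and $\LL G$ are bounded. Two outer points contribute nothing. If $x$ is inner and $\xi$ is outer, then $|\LL G|\lesssim\sqrt r+r/|\xi-y|$.

At inner points, $\nabla\cdot\varphi=4+O(r)$ and $\LL\ln|x-\xi|=1+O(r)$. Moreover, $\LL\ln\sigma=O(r/d(y))$ in the first case and $\LL\ln\sigma=1+O(r)$ in the second. The right side of \eqref{symm} therefore equals $4M(1-M/m_*)+O(\omega)$. Finally, $N=M$ in the first case and $N=2M+O(\omega)$ in the second.
\end{proof}

Let $\lambda(x)$ be the largest $r\le1$ with $M(x,r)\le1$. This function is positive and $1$-Lipschitz on $\bar\Omega$. Choose points $x_1,x_2,\dots$ successively, with $\lambda_i=\lambda(x_i)$, so that $x_i$ minimizes $\lambda$ subject to $|x-x_j|\ge\lambda(x)+\lambda_j$ for all $j<i$. The balls $B_{\lambda_i}(x_i)$ are disjoint, and each has mass one or radius one. The selection thus stops after at most $C$ steps. Considering the first constraint that a point $x$ violates, we find
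\begin{equation}\label{vitali}
\min_i(\lambda_i+|x-x_i|)\le3\lambda(x)\quad\text{for }x\in\bar\Omega.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:static}]
Put $Q=\ln(2+\|J\|_1)$. Lemma~\ref{l:poho} for $r\le r_0e^{-Q}$ and the bound $M\le m$ for larger $r$ give
\begin{equation}\label{Q}
\int_0^1\bigl(M|N-64\pi^2|+\dist(M,32\pi^2\mathbb Z)\bigr)(y,r)\frac{\dd r}r\lesssim Q\quad\text{for }y\in\bar\Omega.
\end{equation}
In \eqref{zV}, use \eqref{Q} for radii above $\lambda(x)$, and use \eqref{jensen} with $\alpha=1$, $N_0=2$ for radii below $\lambda(x)/2$. This yields
\[
\frac z2\le\ln\frac{1+g}{\lambda^4}+CQ,\qquad g(x)=\lambda(x)\int_{B_{\lambda(x)/2}(x)}\frac{u(\xi)}{|x-\xi|}\dd\xi.
\]
Since $\lambda(\xi)\approx\lambda(x)$ in the last integral, Fubini's theorem gives $\int_\Omega g\lambda^{-4}\lesssim1$.

Let $\mathcal A_i$ consist of $1$ and the first radii in $(0,1)$ at which $M_i=M(x_i,\cdot)$ reaches the values $16\pi^2k$, $k\ge1$. Between consecutive points $a<a'$ of $\{0\}\cup\mathcal A_i$, the function $\dist(M_i,32\pi^2\mathbb Z)$ either equals $M_i-M_i(a)$ throughout or is at least $M_i(a')-M_i$ throughout. The first alternative holds if $a=0$. The integrals of these two functions against $\dd r/r$ over $(a,a')$ are
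\[
\int_{a<|x-x_i|<a'}u\ln\frac{a'}{|x-x_i|}\qquad\text{and}\qquad\int_{a<|x-x_i|<a'}u\ln\frac{|x-x_i|}a.
\]
Hence $q(x)=\sum_i\min_{a\in\mathcal A_i}\bigl|\ln(|x-x_i|/a)\bigr|$ satisfies $\int_\Omega uq\lesssim Q$ by \eqref{Q}. By \eqref{vitali},
\[
\int_\Omega\lambda^{-4}e^{-q}\lesssim\sum_i\sum_{a\in\mathcal A_i}\int_0^\infty\varpi(r/a)\frac{\dd r}r\lesssim1.
\]
Now \eqref{gibbs} with $f=\ln((1+g)\lambda^{-4})-q$ gives $\frac12\int_\Omega uz\le\int_\Omega u\ln u+CQ$.
\end{proof}

Trudinger's inequality in $H^2(\Omega)$ gives $\int_\Omega\exp(c|\nabla h|^2/\|h\|_{H^3}^2)\lesssim1$ if $h\ne0$. By \eqref{gibbs}, $\int_\Omega u|\nabla h|^2\lesssim S\D_*$. Consequently
\begin{equation}\label{SD}
\|J\|_1^2\lesssim S\D_*,\qquad-\E(u)\lesssim\ln(2+S\D_*).
\end{equation}

\subsection{The mass near a point of concentration}

\begin{lemma}\label{l:reg}
If $r\le\Lambda^{-2}$ and $M(y,r)\le1$, then $\|u\|_{L^{3/2}(B_{r/2}(y))}\lesssim r^{-4/3}$. Moreover, $M(y,s)\lesssim(s/r)^{4/3}$ for $s\le r$, and $z(y)\le V(y,r)+C$.
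\end{lemma}

\begin{proof}
Put $f=u\exp(V(y,r)+h(y)-v)$. By \eqref{zV} and the H\"older bound for $h$, we have $f\lesssim u$ on $B_r(y)$. Since $\nabla\ln f=\nabla\mu$, it follows that $\int_{B_r(y)}(r^{-2}f+|\nabla\sqrt f|^2)\lesssim r^{-2}$. The Sobolev inequality gives $\|f\|_{L^2(B_{r/2}(y))}\lesssim r^{-2}$. For $x\in B_{r/2}(y)$ we have $N(x,r/2)\le2$ and
\[
\frac{u(x)}{f(x)}\lesssim\exp\Bigl(\frac1{8\pi^2}\int_0^{r/2}N(x,s)\frac{\dd s}s\Bigr).
\]
By \eqref{jensen} with $\alpha=1$, $\|u/f\|_{L^6(B_{r/2}(y))}\lesssim r^{2/3}$. H\"older's inequality and \eqref{zV} give the three assertions.
\end{proof}

Given $y\in\bar\Omega$, write $r=|x-y|$ and set
\[
\tilde u=u\exp\bigl(V(y,r)+h(y)-v\bigr),\qquad X=x-y-C_0r^2\nabla d(x).
\]
As above, $\tilde u\lesssim u$ for $r\le\Lambda^{-2}$. On $\partial\Omega$ we have $X\cdot\nu=d(y)-b+C_0r^2$, which is nonnegative for large $C_0=C_0(\Omega)$. Let $f=f(r)\ge0$ be Lipschitz continuous with compact support in $(0,\Lambda^{-2})$. Expanding $\int_\Omega\nabla\cdot(\tilde ufX)\ge0$ gives
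\begin{equation}\label{tail}
\int_\Omega\tilde ufX\cdot\nabla\mu\ge\int_\Omega\tilde u\Bigl[\Bigl(\frac{N(y,r)}{8\pi^2}f-rf'\Bigr)\frac{X\cdot\nabla r}r-f\,\nabla\cdot X\Bigr].
\end{equation}
Here $X\cdot\nabla r/r=1+O(r)$ and $\nabla\cdot X=4+O(r)$.

\begin{lemma}\label{l:neck}
Let $N(y,a)\ge56\pi^2$, $\theta\in(0,1)$ and $4a\le s\le c\Lambda^{-2}$. The set of $x$ with $s/2\le|x-y|\le s$ and $M(x,\theta|x-y|)\le1$ carries mass at most $C_\theta(a^2s^{-2}+s^2\Lambda^2)$.
\end{lemma}

\begin{proof}
Take $f=(r^2-a^2)_+\chi(r/s)$ in \eqref{tail}. Since $rf'\le2f+2a^2$, and $N\ge56\pi^2$ on the support of $f$, we obtain
\[
\frac12\int_\Omega\tilde uf\le Ca^2+Cs\int_\Omega\tilde uf|\nabla\mu|.
\]
Young's inequality gives $\int_\Omega\tilde uf\lesssim a^2+s^4\Lambda^2$. On the set in question, $f\gtrsim s^2$. There Lemma~\ref{l:reg} and \eqref{zV} also give $z(x)\le V(y,r)+C_\theta$, so $u\le C_\theta\tilde u$.
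\end{proof}

The first consequence is a precise description of very small aggregates.

\begin{lemma}\label{l:deep}
Let $\ell$ be sufficiently large, put $\eps=e^{-\ell}$, and suppose that
\begin{equation}\label{deep}
\Lambda^2\le\ell,\qquad S\le\ell^2,\qquad M(y,\eps^{101})\ge1.
\end{equation}
Then either $d(y)\lesssim\eps^{100}$ or $d(y)\gtrsim\ell^{-3}$. With $m_*=32\pi^2$ in the first case and $m_*=64\pi^2$ in the second,
\[
M(y,s)-M(y,\eps^{50})\lesssim\ell^6s^2\quad\text{for }s\ge\eps^{50},\qquad|M(y,\eps^{32})-m_*|\lesssim\eps^{16}.
\]
\end{lemma}

\begin{proof}
By \eqref{SD}, $\|J\|_1\lesssim\ell^{3/2}$. Lemma~\ref{l:poho} gives $\int_{\eps^{101}}^{\ell^{-2}}|N(y,r)-64\pi^2|\dd r/r\lesssim1$. By monotonicity, $N=64\pi^2+O(1/\ln\ell)$ on $[\eps^{100},\ell^{-3}]$. In particular, $M$ and $N-M$ each increase by less than one on this interval, and $M\ge31\pi^2$ there. If $C\eps^{100}\le d(y)\le c\ell^{-3}$, then $N-M$ would increase from $0$ to at least $31\pi^2$. This proves the alternative.

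For $\eps^{50}\le s\le\ell^{-3}/2$, Lemma~\ref{l:neck} with $a=\eps^{100}$ and $\theta=1/2$ gives $M(y,s)-M(y,s/2)\lesssim\ell s^2$. Summation proves the first estimate, which is trivial for larger $s$. This estimate and the alternative imply $\omega(y,\eps^{32})\lesssim\eps^{16}$. Lemma~\ref{l:poho} at the radius $\eps^{32}$ now gives the second estimate.
\end{proof}

The second consequence is that only quantized masses can concentrate completely.

\begin{lemma}\label{l:quant}
If $m\notin32\pi^2\mathbb N$, there is $k=k(m,\Omega)\in\mathbb N$ such that $\int_\Omega\min\{u,\Lambda^k\}\ge1/k$ for all pairs $(u,v)$ as above.
\end{lemma}

\begin{proof}
Suppose that the inequality fails for some pair for each $k$. We suppress the index $k$ and pass freely to subsequences. Put $\eta=\Lambda^{-\sqrt k}$ and $U=\{\lambda\le\eta\}$, and note that $\eta\Lambda^2\to0$. Lemma~\ref{l:reg} and a covering give $\int_{\Omega\setminus U}u^{3/2}\lesssim\eta^{-6}$. Hence
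\[
\int_{\Omega\setminus U}u\le\frac1k+C\Lambda^{-k/2}\eta^{-6}\to0.
\]

Keep only those points in \eqref{vitali} with $\lambda_i\le3\eta$. We may assume that their number is constant and that all ratios $(\lambda_i+|x_i-x_j|)/\lambda_j$ converge in $[0,\infty]$. If one such limit with $i\ne j$ is finite, discard $x_j$, and repeat. For the remaining points, $|x_i-x_j|/(\lambda_i+\lambda_j)\to\infty$ if $i\ne j$. Moreover, for some $C_1\ge3$ independent of $k$, the set $U$ is covered by the sets
\[
U_i=\{x\in U:\lambda_i+|x-x_i|\le C_1\lambda(x)\}.
\]

Fix $R>1$. For large $k$ we have $\lambda\ge\lambda_i/C_1$ on $B_{2R\lambda_i}(x_i)$. Lemma~\ref{l:reg} and $\|\nabla h\|_8\lesssim\Lambda$ therefore give
\[
\lambda_i\int_{B_{2R\lambda_i}(x_i)}|J|\le C(R,C_1)\lambda_i^{1/2}\Lambda\to0.
\]
By Helly's theorem, $M(x_i,s\lambda_i)\to M_i(s)$ and $N(x_i,s\lambda_i)\to N_i(s)$ for $s\ge1$, where $M_i\ge1$ and $N_i$ are nondecreasing. Integrate Lemma~\ref{l:poho} over $(\lambda_i,R\lambda_i)$ against $\dd r/r$, and let first $k$ and then $R$ tend to infinity. We obtain
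\[
\int_1^\infty\bigl(|N_i-64\pi^2|+\dist(M_i,\{32\pi^2,64\pi^2\})\bigr)\frac{\dd s}s<\infty.
\]
Thus $N_i(\infty)=64\pi^2$ and $M_i(\infty)\in\{32\pi^2,64\pi^2\}$.

Choose $s_0$ with $N_i(s_0)>56\pi^2$ for all $i$. Apply Lemma~\ref{l:neck} with $a=s_0\lambda_i$ and $\theta=1/C_1$ on dyadic shells, recalling that $|x-x_i|\le C_1\eta$ on $U_i$. For large $R$, the mass of $U_i\setminus B_{R\lambda_i}(x_i)$ is at most $C(s_0,C_1)(R^{-2}+\eta^2\Lambda^2)$. The balls $B_{R\lambda_i}(x_i)$ are disjoint for large $k$. Hence $m=\sum_iM_i(\infty)\in32\pi^2\mathbb N$, a contradiction.
\end{proof}

\section{Temporal estimates for the residual and the entropy}\label{s:time}

We now fix a solution and apply the preceding notation at each time. We use the standard Neumann semigroup estimates
\begin{equation}\label{heat}
\|\nabla^iA^je^{-tA}f\|_q\lesssim t^{-\frac i2-j-2(\frac1p-\frac1q)}e^{-t/2}\|f\|_p\quad\text{for }1\le p\le q\le\infty,\ i\in\{0,1\};
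\end{equation}
compare \cite[Lemma~1.3]{W10}. Elliptic regularity and interpolation give the same bound for $i=2$, $p=2$, $q=\infty$. The signal is given by
\begin{equation}\label{duhamel}
v(t)=e^{-tA}v_0+te^{-tA}w_0+\int_0^t\tau e^{-\tau A}u(t-\tau)\dd\tau.
\end{equation}
Since $\int_0^\infty\|\nabla e^{-tA}v_0\|_2^2\dd t\le L^2$, \eqref{heat} yields $\int_t^s\|\nabla v\|_2^2\lesssim L^2+s-t$.

Put $I=\int_\Omega|\nabla\ln u|^2$. The equation $u_t=\nabla\cdot(u\nabla\mu)$ gives $\beta'=-\int_\Omega\nabla\ln u\cdot\nabla\mu$. Hence, for $0<t<s<\Tm$,
\begin{equation}\label{beta}
2\beta'\le-I+\|\nabla v\|_2^2,\qquad\beta(s)+\frac12\int_t^sI\le\beta(t)+C(L^2+s-t).
\end{equation}
The Sobolev inequality also gives $\|\ln u\|_4\lesssim\beta+\sqrt I$.

A \emph{trajectory} is a solution of $\dot y=-\nabla\mu(y,t)$. This field is smooth and tangent to $\partial\Omega$ for $t>0$, and its flow carries $u(t_1)\dd x$ to $u(t)\dd x$. We write $\langle\cdot\rangle$ for the integral over trajectories with respect to the measure $u(t_1)\dd x$ on their starting points. In particular,
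\begin{equation}\label{kinetic}
\langle|\dot y(t)|^2\rangle=\int_\Omega u|\nabla\mu|^2\le\min\{\D,\Lambda^2\}.
\end{equation}

\subsection{The elliptic residual}
In \cite{MLL}, the dissipation controls $A^{-3/4}(A^2v-u)$ in $L^2$ of space and time. We need the exponent $-1/2$. It is what produces the first power of $S$ in \eqref{SD}, on which the proof of Theorem~\ref{thm}(i) depends.

\begin{lemma}\label{l:res}
For $0<t_0<T<\Tm$, one has $\int_{t_0}^T\D_*\lesssim L^2t_0^{-3}+\int_0^T\D$.
\end{lemma}

\begin{proof}
Starting at a small positive time and passing to the limit, we may assume that the solution is smooth and positive up to $t=0$. The signal equations give $h=-A^{-2}v_{tt}-2A^{-1}v_t$. Hence $\|h\|_{H^3}^2\lesssim\|A^{-1/2}v_{tt}\|_2^2+\D$. By \eqref{duhamel},
\[
v_{tt}=\partial_t^2(e^{-tA}v_0+te^{-tA}w_0)+\partial_t(te^{-tA}u_0)+q,\quad q(t)=\int_0^t(1-\tau A)e^{-\tau A}u_t(t-\tau)\dd\tau.
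\]
By \eqref{heat}, the terms other than $q$ contribute $O(L^2t_0^{-3})$.

Let $k_s(\tau,y)=(1-\tau A)e^{-(\tau+s)A}\delta_y$. By \eqref{heat} and duality,
\begin{equation}\label{kernel}
\|\nabla_y^ik_s\|_2\lesssim(\tau+s)^{-1-i/2}\quad\text{for }i=0,1,2,\qquad\|\partial_\tau k_s\|_2\lesssim(\tau+s)^{-2}.
\end{equation}
Extend each trajectory by constants outside $[0,T]$. Then $e^{-sA}q(t)=\langle q_y(s,t)\rangle$, where
\[
q_y(s,t)=\int_0^\infty\dot y(t-\tau)\cdot\nabla_yk_s(\tau,y(t-\tau))\dd\tau.
\]
We have $\|A^{-1/2}q\|_2^2=2\int_0^\infty\|e^{-sA}q\|_2^2\dd s$. By Cauchy--Schwarz and \eqref{kinetic}, it suffices to prove
\begin{equation}\label{single}
\int_0^T\!\!\int_0^\infty\|q_y(s,t)\|_2^2\dd s\dd t\lesssim\int_0^T|\dot y|^2.
\end{equation}

Let $\mathcal M(t)=\sup_{\tau>0}\tau^{-1}\int_{t-\tau}^t|\dot y|$, so that $\int\mathcal M^2\lesssim\int|\dot y|^2$ by the maximal theorem. Define $q_y^0$ like $q_y$, with the argument $y(t-\tau)$ of $\nabla_yk_s$ replaced by $y(t)$. Since $|y(t)-y(t-\tau)|\le\tau\mathcal M(t)$, interpolation in \eqref{kernel} gives
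\[
\|q_y-q_y^0\|_2\lesssim\mathcal M^{1/2}\int_0^\infty|\dot y(t-\tau)|(\tau+s)^{-5/4}\dd\tau\lesssim\mathcal M^{3/2}s^{-1/4}.
\]
The integrand of $q_y$ also equals $\partial_\tau k_s-\frac{\mathrm d}{\mathrm d\tau}[k_s(\tau,y(t-\tau))]$, so $\|q_y\|_2\lesssim1/s$. We use the first bound for $s<\mathcal M^{-2}$ and the second for larger $s$. This gives
\[
\int_0^\infty\|q_y\|_2^2\dd s\lesssim\mathcal M^2+\int_0^\infty\|q_y^0\|_2^2\dd s.
\]

Let $(\phi_n)$ be an orthonormal basis of eigenfunctions of $A$, with eigenvalues $\kappa_n\ge1$. By \eqref{heat}, $\sum_{\kappa_n\le\kappa}|\nabla\phi_n(y)|^2\lesssim\kappa^3$ uniformly in $y$. Put $p(\kappa,t)=\kappa\int_0^\infty(1-\tau\kappa)e^{-\tau\kappa}\dot y(t-\tau)\dd\tau$. Then
\begin{align*}
\int_0^\infty\|q_y^0\|_2^2\dd s&=\frac12\sum_n\kappa_n^{-3}|p(\kappa_n,t)\cdot\nabla\phi_n(y(t))|^2\\
&\lesssim\sum_{j\ge0}\sup_{2^j\le\kappa\le2^{j+1}}|p(\kappa,t)|^2\lesssim\int_0^\infty\bigl(|p|^2+|\kappa\partial_\kappa p|^2\bigr)\frac{\dd\kappa}\kappa.
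\end{align*}
The map $\dot y\mapsto p(\kappa,\cdot)$ has Fourier multiplier $g(\xi/\kappa)$, where $g(\xi)=i\xi/(1+i\xi)^2$. Since $\int_{\mathbb R}(|g|^2+|\xi g'|^2)\dd\xi/|\xi|<\infty$, Plancherel's theorem in $t$ proves \eqref{single}.
\end{proof}

\subsection{The entropy}

\begin{proposition}\label{p:entropy}
For $0<t_1<t_2<\Tm$ and $s>0$,
\[
s\,\bigl|\{t\in(t_1,t_2):S(t)>s\}\bigr|\lesssim\Phi:=1+\|\ln u(t_1)\|_4+\int_{t_1}^{t_2}\beta\Lambda^2.
\]
\end{proposition}

The proof compares two estimates for the density around a very small aggregate. Diffusion keeps this density from being too small. On the other hand, the surrounding cells drift into the aggregate, whose mass is almost fixed by Lemma~\ref{l:deep}, and this forces the density to be small.

Let $\ell$ be large, $\eps=e^{-\ell}$ and $R=\eps^8$. For a trajectory $y$, let $E_y$ be the set of $t\in(t_1,t_2)$ at which \eqref{deep} holds with $y=y(t)$. Put
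\[
a(t)=\frac1{R^2}\int_{B_R(y(t))\setminus B_{R/2}(y(t))}u,\qquad\Phi_y=\Phi+\int_{t_1}^{t_2}\beta|\dot y|^2.
\]
The lower estimate for $a$ rests on a spatial inequality.

\begin{lemma}\label{l:drift}
Let $y\in\bar\Omega$ and $0<r\le2\diam\Omega$ satisfy $M(y,r)\ge20\pi^2$, and let $\rho=(|x-y|^2+r^2)^{-1}$. For $0\le\Theta\in C^1(\bar\Omega)$ put $\NN=\int_\Omega\Theta+(\int_\Omega\rho|\nabla\Theta|^2)^{1/2}$. Then
\[
\int_\Omega\rho^{7/4}\Theta\lesssim\NN,\qquad\int_\Omega(\rho\nabla z-\nabla\rho)\cdot\nabla\Theta\ge\frac c{r^4}\int_{B_r(y)}\Theta-C\NN.
\]
\end{lemma}

\begin{proof}
Take $y=0$ and write $\delta=d(0)$. The potential estimate for smooth domains gives $\Theta(x)\lesssim\int_\Omega\Theta+\int_\Omega|\nabla\Theta(\xi)||x-\xi|^{-3}\dd\xi$. By scaling, $\int\rho(x)^{7/4}|x-\xi|^{-3}\dd x\lesssim\rho(\xi)^{5/4}$. The first assertion follows by Cauchy--Schwarz, since $\int_\Omega(\rho^{7/4}+\rho^{3/2})\lesssim1$. The trace inequality in $W^{1,1}$ then gives
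\begin{equation}\label{trace}
\int_\Omega\rho^{3/2}\Theta+\int_{\partial\Omega}\rho\Theta\lesssim\NN.
\end{equation}

For $s\ge r$ define
\[
X_s=-\tfrac12\nabla(|x|^2+s^2)^{-1},\quad X_s^*=-\tfrac12\nabla(\sigma(x,0)^2+s^2)^{-1},\quad T(s)=-\int_\Omega X_s\cdot\nabla\Theta.
\]
Write $F\sim F'$ if $\int_\Omega|F-F'|^2/\rho\lesssim1$. In that case $\int_\Omega(F-F')\cdot\nabla\Theta=O(\NN)$. We claim that, for $\xi\in\Omega$,
\begin{equation}\label{sim}
\begin{gathered}
\rho\nabla_x\ln|x-\xi|\sim X_{\max\{r,|\xi|\}},\qquad\rho\nabla_x\ln\sigma(x,\xi)\sim X_{\max\{r,|\xi|,\delta\}},\\
X_s^*\sim X_{\max\{s,\delta\}}.
\end{gathered}
\end{equation}
In each relation let $s'$ be the index on the right. For $|x|\ge Cs'$, both sides equal $x/|x|^4+O(s'/|x|^4)$, and $1/\rho\lesssim|x|^2$. For $|x|\le Cs'$, we have $1/\rho\lesssim s'^2$, and the fields $X_{s'}$ and $X_s^*$ are $O(s'^{-3})$. In the first two relations, let $\tau$ denote $|x-\xi|$ and $\sigma(x,\xi)$, respectively. Then $\rho^{-1/2}+\tau\gtrsim s'$, so
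\[
\rho|\nabla\ln\tau|^2\lesssim s'^{-2}(|x|^{-2}+|x-\xi|^{-2}).
\]
Integration over the two regions proves \eqref{sim}.

By \eqref{sigma}, $(X_s+X_s^*)\cdot\nu=O(\rho)$ on $\partial\Omega$, and
\[
\nabla\cdot(X_s+X_s^*)=p_s+O(\rho^{3/2}),\qquad p_s=\frac{4s^2}{(|x|^2+s^2)^3}+\frac{4s^2}{(\sigma(x,0)^2+s^2)^3}.
\]
With $P(s)=\int_\Omega p_s\Theta\ge0$, integration by parts, \eqref{trace} and \eqref{sim} give
\[
T(s)+T(\max\{s,\delta\})=P(s)+O(\NN).
\]
Taking $s=\max\{r,\delta\}$ shows that $T(\max\{r,\delta\})\ge-C\NN$. Hence $T(r)\le P(r)+C\NN$. Also $\rho\nabla_xH(\cdot,\xi)\sim0$ by Lemma~\ref{l:green}. Therefore
\begin{align*}
\int_\Omega(\rho\nabla z-\nabla\rho)\cdot\nabla\Theta&=\frac1{8\pi^2}\int_\Omega u(\xi)P(\max\{r,|\xi|\})\dd\xi-2T(r)+O(\NN)\\
&\ge\Bigl(\frac{20}8-2\Bigr)P(r)-C\NN.
\end{align*}
Since $p_r\gtrsim r^{-4}$ on $B_r(0)$, the proof is complete.
\end{proof}

\begin{lemma}\label{l:lower}
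Every trajectory satisfies $\int_{E_y}\ln(1+1/a)\dd t\lesssim\Phi_y$.
\end{lemma}

\begin{proof}
On $E_y$ we have $M(y,R/2)\ge28\pi^2$ by Lemma~\ref{l:deep}, so we may assume $m\ge28\pi^2$. Define $r_*(t)\in(0,\diam\Omega)$ by
\[
\int_\Omega u\,\chi\Bigl(\frac{|x-y(t)|}{r_*}\Bigr)\dd x+\Bigl(\frac{r_*}{\diam\Omega}\Bigr)^{1/2}=24\pi^2.
\]
The derivative of the left side in $r_*$ is at least $cr_*^{-1/2}$, and its derivative in $t$ is $O((\Lambda+|\dot y|)/r_*)$. Hence $r=\max\{R,2r_*\}$ satisfies $|\dot r|\lesssim(\Lambda+|\dot y|)r^{-1/2}$. Moreover, $M(y,r)\ge20\pi^2$ at all times, and $r=R$ on $E_y$. The weight $\rho=(|x-y(t)|^2+r(t)^2)^{-1}$ obeys $|\rho_t|\lesssim(\Lambda+|\dot y|)\rho^{7/4}$.

With $s=u/\rho$ and $g(s)=\ln(1+1/s)$, put
\[
Y(t)=\int_\Omega\rho g(s),\qquad\Theta=g(s)-sg'(s)=g(s)+\frac1{1+s}.
\]
Then $0\le Y\lesssim1+\|\ln u\|_4$ and $\int_\Omega\Theta\lesssim\beta$. Since $\nabla\Theta=-sg''\nabla s$ and $0\le s^2g''\le1$, the equation for $u$ gives
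\begin{align*}
Y'&=-\int_\Omega\rho g''|\nabla s|^2+\int_\Omega\rho_t\Theta-\int_\Omega(\rho\nabla v-\nabla\rho)\cdot\nabla\Theta\\
&\le-\int_\Omega\rho|\nabla\Theta|^2-\frac c{r^4}\int_{B_r(y)}\Theta+C(\Lambda+|\dot y|)\NN\\
&\le-\frac c{r^4}\int_{B_r(y)}\Theta+C\beta(\Lambda^2+|\dot y|^2).
\end{align*}
The second line uses Lemma~\ref{l:drift} and $\int_\Omega\rho|\nabla h|^2\lesssim\Lambda^2$. When $r=R$, Jensen's inequality for the convex function $g$ on $B_R(y)\setminus B_{R/2}(y)$ gives $R^{-4}\int_{B_R(y)}\Theta\gtrsim\ln(1+1/a)$. Integration in time proves the lemma.
\end{proof}

\begin{lemma}\label{l:upper}
Every trajectory satisfies $\int_{E_y}a\dd t\lesssim\sqrt\eps\,\Phi_y$.
\end{lemma}

\begin{proof}
Write $r=|x-y(t)|$ and define
\[
f(r)=R^{-5}(r^3-\eps^{33})_+\chi(r/R),\qquad\zeta(r)=c_\eps\int_r^\infty sf(s)\dd s,\qquad\psi(r)=\frac r{R^2+r^2},
\]
where $c_\eps\approx1$ is chosen so that $\zeta(0)=1$. Put $M_\zeta(t)=\int_\Omega u\zeta$ and $n(t)=\int_\Omega u\psi^2$. Then
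\begin{equation}\label{rates}
M_\zeta'=c_\eps\int_\Omega uf\,(x-y)\cdot(\nabla\mu+\dot y),\qquad|(\sqrt n)'|\lesssim R^{-2}(\Lambda+|\dot y|).
\end{equation}
Also $rf\lesssim\psi$, $rf\lesssim R\psi^2$ and $a\lesssim n$. Fix $m_*\in\{32\pi^2,64\pi^2\}$ and set
\[
\tau=\eps^{31/2},\qquad\vartheta(t)=\chi(\eps\sqrt n)\cdot\begin{cases}\chi(d(y)/\eps^{13})&\text{if }m_*=32\pi^2,\\1-\chi(d(y)/\eps^6)&\text{if }m_*=64\pi^2.\end{cases}
\]
We claim that
\begin{equation}\label{influx}
M_\zeta'\ge ca-C\eps(\Lambda^2+|\dot y|^2)\quad\text{whenever }\vartheta\ne0\text{ and }|M_\zeta-m_*|<\tau.
\end{equation}

At such a time $n\le4\eps^{-2}$, so the term containing $\dot y$ in $M_\zeta'$ is $O(\eps|\dot y|)$. If $\Lambda>\eps^{-2}$, then both $a$ and $\int_\Omega urf|\nabla\mu|\lesssim\Lambda/\eps$ are $O(\eps\Lambda^2)$, and \eqref{influx} follows.

Let $\Lambda\le\eps^{-2}$. On the shell $\Sigma=\{\eps^{13}\le r\le\eps^6\}$ we have $\psi\gtrsim\eps^{-3}$, so $\Sigma$ carries mass $O(\eps^4)$. Thus $M(y,\eps^{13})\ge m_*-C\eps^4$, and $N(y,\eps^{11})\ge60\pi^2$ for either value of $m_*$. Consider $x$ in the support of $f$, where $\eps^{11}\le r\le2\eps^8$. Up to a bounded term independent of $x$, the difference $z(x)-V(y,r)$ equals
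\[
\frac1{8\pi^2}\int_\Omega u(\xi)\Bigl[\ln\frac{\max\{r,|y-\xi|\}}{|x-\xi|}+\ln\frac{\max\{r,\sigma(y,\xi)\}}{\sigma(x,\xi)}\Bigr]\dd\xi+O(\sqrt r).
\]
For $\xi\notin\Sigma$ both logarithms are $O(\eps^2)$, because $d(y)\le2\eps^{13}$ or $d(y)\ge\eps^6$. By Lemma~\ref{l:reg} on $B_{r/2}(x)\subset\Sigma$, the contribution of $\Sigma$ is bounded in absolute value by
\[
C\ell\eps^4+C\int_0^{\eps^{14}}M(x,s)\frac{\dd s}s\lesssim\ell\eps^4.
\]
Moreover, $|h(x)-h(y)|\lesssim\Lambda\sqrt R\le\eps^2$. Hence $u=c_1(1+O(\eps^2))\tilde u$ on the support of $f$, with $c_1\approx1$ independent of $x$. Since $X=x-y+O(r^2)$ and $\int_\Omega urf|\nabla\mu|\lesssim\Lambda/\eps$, we obtain
\[
\int_\Omega uf\,(x-y)\cdot\nabla\mu=c_1\int_\Omega\tilde ufX\cdot\nabla\mu+O(\eps\Lambda).
\]
On the support of $f$ we have $rf'\le3f+3\eps^9R^{-2}\le3f+C\eps^3\psi^2$. Since $60/8-3-4=1/2$, \eqref{tail} bounds the last integral from below by $\frac14\int_\Omega\tilde uf-C\eps^3n\ge ca-C\eps$. This proves \eqref{influx}.

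Now put $Z=\vartheta\cdot\max\{-\tau,\min\{M_\zeta-m_*,\tau\}\}$. By \eqref{rates}, $\tau|\vartheta'|\lesssim\sqrt\eps(\Lambda+|\dot y|)$. Hence, almost everywhere,
\[
Z'\ge ca\,\vartheta\,\mathbf 1_{\{|M_\zeta-m_*|<\tau\}}-C\sqrt\eps(\Lambda^2+|\dot y|^2).
\]
At each time in $E_y$, Lemma~\ref{l:deep} gives $n\lesssim\ell^7$, by summation over dyadic shells. For the value of $m_*$ given by that lemma, we then have $\vartheta=1$ and $|M_\zeta-m_*|\le C\ell^6\eps^{16}<\tau$. Integrate in time, use $|Z|\le\tau$, and add the results for the two values of $m_*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:entropy}]
Distinguishing $a\le\eps^{1/4}$ from $a>\eps^{1/4}$ shows that $\ln(1+1/a)+a/\sqrt\eps\gtrsim\ell$. Lemmas~\ref{l:lower} and~\ref{l:upper} thus give $\ell|E_y|\lesssim\Phi_y$. By \eqref{kinetic}, $\ell\langle|E_y|\rangle\lesssim\Phi$.

Consider a time with $\Lambda^2\le\ell$. If $M(x,\eps^{101}/2)\le1$ for all $x$, then Lemma~\ref{l:reg} gives $\int_\Omega u^{3/2}\le\eps^{-C}$. Jensen's inequality then yields $S\le C_1\ell$, with $C_1=C_1(m,\Omega)$. If instead $C_1\ell<S\le2C_1\ell$ and $\ell\ge2C_1$, then some ball of radius $\eps^{101}/2$ has mass greater than one, and \eqref{deep} holds at all its points. Such a time belongs to $E_y$ for a set of trajectories of measure at least one. By Fubini's theorem and Chebyshev's inequality,
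\[
|\{C_1\ell<S\le2C_1\ell\}|\le\langle|E_y|\rangle+|\{\Lambda^2>\ell\}|\lesssim\Phi/\ell.
\]
Summation over $\ell=2^js/C_1$, $j\ge0$, proves the claim for large $s$. For the remaining $s$ it follows from $\Phi\ge t_2-t_1$.
\end{proof}

\section{The closed spacetime estimate and its consequences}\label{s:closed}

\begin{proof}[Proof of Proposition~\ref{p:closed}]
Let $\Psi$ be the argument of the logarithm in \eqref{closed}, with $\beta(t)$ omitted if $m\notin32\pi^2\mathbb N$. By \eqref{reduced}, \eqref{SD} and the monotonicity of $\F$, it suffices to show that
\begin{equation}\label{goodtime}
S(t')+\Lambda(t')\le\Psi^C\quad\text{for some }t'\in[t,t+\delta].
\end{equation}
Lemma~\ref{l:res} gives $\int_t^{t+\delta}\Lambda^2\le\Psi^C$.

We first show that $\beta_*:=\min_{[t,t+\delta/3]}\beta\le\Psi^C$. This is immediate if $m\in32\pi^2\mathbb N$. Otherwise we follow Nash's argument for logarithmic integrals \cite{Nash}. Let $\overline{\ln u}=(1+m-\beta)/|\Omega|$ be the mean of $\ln u$. Lemma~\ref{l:quant} and Poincar\'e's inequality give
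\[
c\beta-C\le\int_\Omega\min\{u,\Lambda^k\}(\ln u-\overline{\ln u})\le C\Lambda^k\sqrt I.
\]
Thus $\beta^2\lesssim\Lambda^{2k}(1+I)$, and \eqref{beta} yields $(1/\beta)'\ge c\Lambda^{-2k}-(1+\|\nabla v\|_2^2)/\beta^2$. By integration and Jensen's inequality,
\[
\frac{CL^2}{\beta_*}\ge\int_t^{t+\delta/3}\Lambda^{-2k}\ge\Psi^{-C}.
\]
This proves the bound for $\beta_*$.

By \eqref{beta}, both $\beta$ and the integral of $I$ are now at most $\Psi^C$ on $[t+\delta/3,t+\delta]$. Choose $t_1\in[t+\delta/3,t+2\delta/3]$ with $I(t_1)\le\Psi^C$. Then Proposition~\ref{p:entropy} applies on $(t_1,t+\delta)$ with $\Phi\le\Psi^C$. Together with Chebyshev's inequality for $\Lambda$, it gives \eqref{goodtime}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}\,\textup{(i)} and \textup{(ii)}]
We may assume $\F(0)\le0$. Then $P=-\F$ is nonnegative and nondecreasing, and $\int_0^s\D\le P(s)$. Let $t,\delta$ be as in Proposition~\ref{p:closed}, and put $t_n=t+(1-2^{-n})\delta$. By \eqref{closed} and \eqref{beta},
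\[
P(t_n)\le C\ln\Bigl(2+\frac{L+\beta(t)}\delta\Bigr)+Cn+\frac12P(t_{n+1}).
\]
Since $P(t+\delta)<\infty$, iteration gives
\begin{equation}\label{apriori}
P(t)\le C\ln\Bigl(2+\frac{L+\beta(t)}\delta\Bigr).
\end{equation}
Again $\beta(t)$ can be omitted if $m\notin32\pi^2\mathbb N$.

For (ii), let $T=\min\{1,\Tm\}$ and take $t=\delta=T/3$. Under the hypothesis on $u_0$, the function $\beta$ is continuous at zero, and \eqref{beta} gives $\beta(t)\lesssim L^2$. In either case \eqref{apriori} yields $-\F(0)\le C\ln(2L/T)$, which is (ii).

For (i), suppose that $\Tm=\infty$. In what follows, the meaning of ``large'' depends on the data, but the constants do not. By \eqref{beta}, \eqref{apriori} with $\delta=1$, and Lemma~\ref{l:res},
\[
\beta(t)+\int_1^tI\le Ct,\qquad P(t)\le C\ln t,\qquad\int_1^t\D_*\le C\ln t\quad\text{for large }t.
\]
The last bound provides arbitrarily large $T=2^n$ with $\int_T^{2T}\D_*\le C$. Choose $t_1\in[T,3T/2]$ with $I(t_1)\le C$. On $(t_1,2T)$, Proposition~\ref{p:entropy} holds with $\Phi\le CT^2$. For a suitable $C_2=C_2(m,\Omega)$, the subsets of this interval on which $S>C_2T$ and on which $\D_*>C_2/T$ therefore each have measure at most $T/8$. The interval has length at least $T/2$, so $S\D_*\le C_2^2$ at some time $t'$. By \eqref{reduced} and \eqref{SD},
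\[
-\F(0)\le-\F(t')\le C\ln(2+C_2^2)=:K.\qedhere
\]
\end{proof}

The remaining assertions need an extension criterion. Its second step, from uniform integrability to boundedness, is in the spirit of \cite{BL}.

\begin{lemma}\label{l:ext}
Suppose that there are $N_0<64\pi^2$, $r\in(0,1]$ and $t_0<\Tm$ with $N(x,r)\le N_0$ for all $x\in\Omega$ and $t\in(t_0,\Tm)$. Then the solution is global and bounded.
\end{lemma}

\begin{proof}
Constants in this proof may depend on the solution, $N_0$ and $r$. We may assume $N_0\ge1$. Choose $\alpha\in(N_0/16\pi^2,4)$ and put $\theta=8\pi^2\alpha/N_0>1/2$. By \eqref{zV} and \eqref{jensen}, $\int_\Omega e^{\theta z}\le C$. Then \eqref{gibbs} gives
\[
\F(0)\ge\E(u)\ge\Bigl(1-\frac1{2\theta}\Bigr)\int_\Omega u\ln u-C,
\]
so $S$ is bounded. For each $\eta>0$ there is thus $k$ with $\|(u-k)_+\|_1\le\eta$ at all times.

Let $U$ and $W$ be the suprema of $u$ and $|\nabla v|$ on $\Omega\times(0,T)$, where $T<\Tm$. By \eqref{duhamel} and \eqref{heat},
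\[
W\le C_\eta+C\int_0^\infty\tau^{1/2}\min\{U,\eta\tau^{-2}\}\dd\tau\le C_\eta+C\eta^{3/4}U^{1/4}.
\]
The variation-of-constants formula for $u$ over intervals of length at most $\tau\le1$ gives $U\le\|u_0\|_\infty+C\tau^{-2}+C\sqrt\tau\,UW$. With $\sqrt\tau=c/(1+W)$ we obtain $U\le C(1+W)^4\le C_\eta+C\eta^3U$. For small $\eta$ this bounds $U$ independently of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}\,\textup{(iii)}]
Let $32\pi^2<m_1<m$ and $x_0\in\partial\Omega$. For small $r$, choose $\phi\in C_c^\infty(B_r(x_0))$ with $\int_\Omega\phi=1$ and $0\le\phi\le Cr^{-4}$. Put
\[
u_0=m_1\phi+\frac{m-m_1}{|\Omega|},\qquad w_0=A^{-1}u_0,\qquad v_0=A^{-2}u_0.
\]
By Lemma~\ref{l:green}, $G\ge-C$ everywhere and $G\ge\frac1{4\pi^2}\ln\frac1r-C$ on $B_r(x_0)\times B_r(x_0)$. Hence
\[
\F(0)=\E(u_0)\le\Bigl(4m_1-\frac{m_1^2}{8\pi^2}\Bigr)\ln\frac1r+C\to-\infty\quad\text{as }r\to0,
\]
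and (i) applies. In the radial case, take $x_0$ at the center, $\phi$ radial and $m_1>64\pi^2$. The same estimate then holds with $16\pi^2$ in place of $8\pi^2$.

For the converse we show that some mass remains diffuse up to any finite time; see \cite{Res} for a planar counterpart. Suppose that $\Tm<\infty$. By \eqref{beta}, $\beta$ is bounded on $(\Tm/2,\Tm)$. Jensen's inequality gives $\int_\Omega\min\{u,1\}\ge|\Omega|e^{-\beta/|\Omega|}\ge2c_0$ there, for some $c_0>0$. Thus $M(x,r)\le m-c_0$ for all $x$ and all small $r$. If $m\le32\pi^2$, then $N\le2M\le64\pi^2-2c_0$, contradicting Lemma~\ref{l:ext}.

For a radial solution in a ball, $N(x,r)=M(x,r)$ if $d(x)\ge Cr$. At all other points, symmetry gives $N(x,r)\lesssim r^3$. The same contradiction therefore arises if $m\le64\pi^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}\,\textup{(iv)}]
Let $\Tm=\infty$. Applying (i) at each positive time gives $\F\ge-K$, so $\int_0^\infty\D<\infty$. By \eqref{goodtime}, each interval $[t,t+1]$ with $t\ge1$ contains a time $t'$ at which $S$ is bounded independently of $t$. There is thus a fixed $r\in(0,1)$ such that $M(x,2r)\le1$ for all $x$ at these times. Testing the equation for $u$ with $\chi(|\cdot-x|/r)$ gives
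\[
\int_{B_r(x)}u(t)\le1+\frac Cr\int_t^{t+1}\sqrt{\D}\le2\quad\text{for large }t.
\]
By Lemma~\ref{l:ext}, the solution is bounded.

Parabolic regularity now makes the orbit for $t\ge1$ precompact in $C^2(\bar\Omega)^3$. By LaSalle's principle, $\D$ vanishes on its limit set. There $u_t=v_t=0$ and $w=Av$, so the limit set consists of steady states of mass $m$. Hence every global solution has $\F(0)\ge\F_*(m)$. Conversely, steady states are global solutions. Thus $\F_*(m)\ge-K$, and the blow-up criterion fails for every threshold larger than $\F_*(m)$.
\end{proof}

\end{document}
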